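\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem*{known}{Theorem}
\newtheorem{corollary}{Corollary}[theorem]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{question}{Question}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\newtheorem{observation}[lemma]{Observation}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbf H}
\newcommand{\KK}{\mathcal K}
\newcommand{\ee}{\mathbf e}
\newcommand{\dv}{\mathsf d}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Aut}{\operatorname{Aut}}

\title{Square-free numbers of spanning trees, via a walk on groups with a pairing}
\author{Claude}
\date{Autonomous unpublished manuscript}

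\begin{document}
\maketitle

\begin{abstract}
We prove that, for every fixed $0<q<1$, the number of spanning trees of the random graph $G(n,q)$ is square-free with probability tending to $\zeta(2)^{-1}\zeta(3)^{-1}\zeta(5)^{-1}\zeta(7)^{-1}\cdots=0.4824\ldots$. This is the value predicted by the Cohen--Lenstra type heuristic for sandpile groups. Splitting the vertices of a graph one at a time produces a walk on finite abelian groups with a pairing. We use the reversibility of its steps to show that the number of spanning trees has nearly as much entropy as its size allows. This rules out large square factors.
\end{abstract}

\section{Introduction}

This paper concerns the square factors of the number of spanning trees of a random graph. We begin with what is known for one prime at a time.

Let $\Gamma$ be a connected graph with $\tau(\Gamma)$ spanning trees. The cokernel of its reduced Laplacian is the \emph{sandpile group} $\Jac(\Gamma)$. It has order $\tau(\Gamma)$ and carries a perfect symmetric pairing with values in $\Q/\Z$. From now on $0<q<1$ is fixed, $\Gamma$ is the Erd\H{o}s--R\'enyi graph $G(n,q)$, and $\tau=\tau(\Gamma)$.

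\begin{question}
As $n\to\infty$, how likely is $\tau$ to be square-free?
\end{question}

The heuristic of \cite{CLP,CKLPW} is based on the following probability measure on isomorphism classes of finite abelian $p$-groups with a perfect symmetric pairing:
\begin{equation}\label{eq:mu}
\mu_p(G)=\frac{\prod_{i\ge1}(1-p^{1-2i})}{|G|\,|\Aut G|}.
\end{equation}
Throughout, $\Aut G$ denotes the automorphisms that preserve the pairing.

\begin{known}[Wood \cite{Wood}]
Fix a finite set of primes. As $n\to\infty$, the corresponding Sylow subgroups of $\Jac(\Gamma)$ converge jointly in law to independent random groups. The limit at $p$ is the underlying group of a sample from $\mu_p$.
\end{known}

In particular,
\begin{equation}\label{eq:local}
\lim_{n\to\infty}\PP(p^2\nmid\tau)=(1-p^{-2})\prod_{i\ge1}(1-p^{-2i-1}).
\end{equation}
The product of these numbers over all $p$ is the conjectured answer to Question 1, and Wood showed that it is an upper bound. A lower bound requires control of all primes at once, and $\tau$ is roughly $(qn)^n$. To our knowledge, no positive lower bound was known.

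\begin{remark}
Nguyen and Wood \cite{NW} found the limiting probability that $\Jac(\Gamma)$ is cyclic when $q=1/2$, answering a question of Lorenzini \cite{Lor}. Cyclicity can be read from the ranks of the Laplacian modulo primes. These ranks do not distinguish $\Z/p$ from $\Z/p^2$, so they do not answer Question 1.
\end{remark}

\subsection{The present paper}

\paragraph{A reversible walk on groups with a pairing.}
Lvov \cite{Lvov} studied the corners of a Haar random symmetric matrix over $\Z_p$. We use two of his findings.
\begin{itemize}
\item When a row and a column are added, the new group with pairing is determined by the old one, an element $g$ of it, and a lift of $-\langle g,g\rangle$.
\item This step can be run backwards, and the automorphism group of the data is the same in both directions. This is why his Markov chain is reversible with respect to \eqref{eq:mu}.
\end{itemize}

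\paragraph{Random graphs.}
Splitting a vertex in two adds a row and a column to the Laplacian. The element $g$ is now produced by fewer than $n$ coin tosses, while the group has about $(qn)^n$ elements. So $g$ is far from uniform once the graph is given. We will see that $g$ has nearly full entropy if only the \emph{isomorphism class of the group} is given. Reversibility enters as a conservation law for entropy.

\paragraph{Main results.}
The first result answers Question 1.

\begin{theorem}\label{thm:sf}
For every fixed $0<q<1$,
\[
\lim_{n\to\infty}\PP(\tau\text{ is square-free})=\frac1{\zeta(2)}\prod_{i\ge1}\frac1{\zeta(2i+1)}=0.4824\ldots
\]
\end{theorem}

It follows from Wood's theorem and a tail estimate.

\begin{theorem}\label{thm:tail}
There is $C=C(q)$ such that, for all $n$ and all $y\ge1$,
\[
\PP(p^2\mid\tau\text{ for some prime }p>y)\le C\bigl(y^{-1}+n^{-1/6}\bigr).
\]
\end{theorem}

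The same estimate extends the theorem of Nguyen and Wood to every density.

\begin{corollary}\label{cor:cyc}
For every fixed $0<q<1$, the probability that $\Jac(\Gamma)$ is cyclic tends to $\prod_{i\ge1}\zeta(2i+1)^{-1}$.
\end{corollary}

\subsubsection{The entropy of the number of spanning trees}

The main new ingredient is proved in \S\ref{sec:entropy}. Write $\HH$ for Shannon entropy, with natural logarithms.

\begin{theorem}\label{thm:ent}
Let $N=\max(\tau,1)$. There is a constant $C$ such that, for large $n$,
\[
\HH(N)\ge \E\log N-(\log n)^C .
\]
\end{theorem}

Any random positive integer $N\le n^n$ has $\HH(N)\le\E\log N+O(\log n)$, so only the exponent $C$ could be improved.

Theorem \ref{thm:ent} also bears on Sedl\'a\v{c}ek's problem of counting the values of $\tau$. Exponential lower bounds were found in \cite{CKP,ABG}, and Jain \cite{Jain} obtained $n^{cn}$ for every $c<1/4$. Cayley's formula gives the upper bound $n^{n-2}+1$.

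\begin{corollary}\label{cor:spec}
On simple graphs with $n$ vertices, $\tau$ takes $n^ne^{-o(n)}$ distinct values.
\end{corollary}

\subsubsection{Other work, and ideas taken from it}

Hodges \cite{Hodges} added the pairing to Wood's theorem. Shen \cite{Shen} used corners to obtain convergence rates for symmetric matrices at a fixed set of primes. Ferber, Jain, Sah and Sawhney \cite{FJSS} found the rank distribution of symmetric sign matrices modulo primes up to $\exp(cn^{1/4})$.

Our treatment of primes of moderate size adapts the strategy of \cite{FJSS,NW} to the modulus $p^2$. It uses the decoupling of \cite{CTV} and a greedy inverse Littlewood--Offord argument in the manner of \cite{TV,CJMS}. Vertex splitting is a close relative of the reshuffling of neighbours in \cite{NW}. From that paper we also take the device of restricting a union bound to the primes dividing an earlier determinant. The proof of Theorem \ref{thm:ent} was guided by entropy sumset inequalities \cite{Tao}, by sums of dilates \cite{Bukh}, and by the idea of conditioning on many exchangeable variables \cite{Mon}. It does not use the results of these three papers.

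\section{Outline of the proof of Theorem \ref{thm:tail}}

\subsection{Notation}

We take $n$ large. The letters $c,C$ denote positive constants that depend only on $q$ and may change from line to line.
\begin{itemize}
\item $\beta=q(1-q)$ and $K=2\lceil(\log n)^{14}\rceil$.
\item $\ee(t)=e^{2\pi it}$, and $\|t\|$ is the distance from $t$ to $\Z$.
\item $\dv(N)$ is the number of divisors of $N$.
\end{itemize}
We will often use Gibbs' inequality. For a discrete random variable $X$ and a positive function $\omega$,
\begin{equation}\label{eq:gibbs}
\HH(X)\le-\E\log\omega(X)+\log\sum_x\omega(x).
\end{equation}

\subsection{The groups associated with a graph}

By a \emph{divisor} on a multigraph we mean an integer combination of vertices whose coefficients sum to zero. The Laplacian of a function $\phi$ on the vertices is $\mathcal L\phi(y)=\sum_{y'\sim y}(\phi(y)-\phi(y'))$. We call $\phi$ \emph{harmonic at $y$} if $\mathcal L\phi(y)=0$. The sandpile group is the group of divisors modulo Laplacians of integer functions. Its characters are the harmonic functions to $\Q/\Z$, modulo constants.

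\begin{definition}
Fix $K$ disjoint pairs of vertices $\{u_l,v_l\}$, $1\le l\le K$. These vertices are \emph{special} and the others are \emph{ordinary}. Let $\Sigma$ be the subgraph of $\Gamma$ induced on the special vertices. Let $\Gamma_k$ be the multigraph obtained by merging $u_l$ with $v_l$ for every $l>k$ and deleting loops. Put $G_k=\Jac(\Gamma_k)$ if $\Gamma_k$ is connected, and $G_k=0$ otherwise. Put $N_k=|G_k|$.
\end{definition}

Thus $\Gamma_K=\Gamma$ and $N_k\le(2n)^n$. Outside an event of probability $e^{-cn}$, the graph $\Gamma$ is connected, and then so is every $\Gamma_k$. On $\Gamma_k$ we have two kinds of divisors, which we call \emph{marks}:
\[
e_l=u_l-v_l\quad(l\le k),\qquad x_j=\sum_{y\sim u_j\text{ in }\Gamma}(u_j-y)\quad(j>k).
\]

The groups $G_k$ come from the corners of a single matrix. Fix an ordinary vertex $o$. Consider the quadratic form $\sum_{yy'\in\Gamma}(\phi(y)-\phi(y'))^2$ on integer functions vanishing at $o$. As a basis take first the indicators of the other ordinary vertices and of the $K$ pairs, and then the indicators of $u_1,\dots,u_K$. Let $M_k$ be the corner of the Gram matrix that ends at $u_k$.

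When $\Gamma_k$ is connected, $G_k=\operatorname{coker}M_k$, with the pairing $z^TM_k^{-1}z'\bmod\Z$. The mark $e_l$ is the coordinate vector of $u_l$, and $x_j$ is the truncated column of $u_j$. The diagonal entries of the positive definite matrix $M_k^{-1}$ are effective resistances, so all its entries are at most $n$ in absolute value.

\begin{observation}\label{obs:coins}
For $j>k$, call an ordinary vertex \emph{free for $j$} if it has exactly one edge to $\{u_j,v_j\}$. This has probability $2\beta$ and is determined by $\Gamma_k$. Given $\Gamma_k$ and $\Sigma$, these edges go to $u_j$ or to $v_j$ according to independent fair coins.
\end{observation}

\begin{observation}\label{obs:merge}
Let $\mathcal H$ be the space of $\mathbb F_p$-valued harmonic functions on a multigraph. Take disjoint pairs $\{a_i,a_i'\}$ such that the functionals $\phi(a_i)-\phi(a_i')$ are independent on $\mathcal H$, and merge each pair. The harmonic functions on the new multigraph are exactly the $\phi\in\mathcal H$ with $\phi(a_i)=\phi(a'_i)$ for all $i$. Indeed, the Laplacian of such a function on the old multigraph has the form $\sum t_i(a_i-a_i')$. It is orthogonal to $\mathcal H$, so every $t_i$ is zero.
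\end{observation}

\subsection{The relation between $G_k$ and $G_{k+1}$}

The next lemma is the description of a step given in \cite{Lvov}, written for cokernels over $\Z$. Suppose that $\Gamma$ is connected. Let $g\in G_k$ be the class of $x=x_{k+1}$, and let $e\in G_{k+1}$ be the class of $e_{k+1}$. Put
\begin{gather*}
Q=\deg(u_{k+1})-x^TM_k^{-1}x=N_{k+1}/N_k,\\
H=\{(h,t)\in G_k\times\Q:\ t\equiv-\langle g,h\rangle \bmod \Z\}.
\end{gather*}

\begin{lemma}\label{lem:step}
\leavevmode
\begin{itemize}
\item[(A)] We have $G_k=H/\Z(0,1)$ and $G_{k+1}=H/\Z(g,Q)$. The element $e$ is the class of $(0,1)$. The pairing of $(h,t)$ with $(h',t')$ in $G_{k+1}$ is $\langle h,h'\rangle+tt'/Q$.
\item[(B)] Sending $(h,t)$ to its class in $G_{k+1}$, together with the number $t/Q$, identifies $H$ with $\{(h',t')\in G_{k+1}\times\Q:\ t'\equiv\langle e,h'\rangle\}$.
\end{itemize}
\end{lemma}

\begin{proof}
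The map $(z,i)\mapsto([z],\,i-x^TM_k^{-1}z)$ takes the integer vectors onto $H$. Its kernel is spanned by all columns of $M_{k+1}$ but the last, and the last column goes to $(g,Q)$. The formula for the pairing is the block formula for $M_{k+1}^{-1}$. This proves (A).

For (B), the pairing of $e$ with $(h,t)$ is $t/Q$. Moreover, adding $(g,Q)$ keeps the class in $G_{k+1}$ fixed and increases $t/Q$ by $1$.
\end{proof}

We record that $1/n\le Q\le n$, and that
\begin{equation}\label{eq:step}
G_k/\Z g\cong G_{k+1}/\Z e,\qquad\langle g,g\rangle\equiv-Q,\qquad\langle e,e\rangle\equiv1/Q.
\end{equation}

\subsection{Deduction of the main results}

Primes of moderate size are covered by the following proposition, proved in \S\ref{sec:deferred}.

\begin{proposition}\label{prop:medium}
There is $p_0=p_0(q)$ such that every prime $p_0\le p\le\exp(n^{1/5})$ satisfies $\PP(p^2\mid\tau)\le6p^{-2}+e^{-c\sqrt n}$.
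\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:tail}]
We may assume that $y\ge p_0$. Put $z=\exp(n^{1/5})$. By Proposition \ref{prop:medium}, the primes in $(y,z]$ contribute at most $C/y+e^{-c\sqrt n}$.

Let $\mathcal B$ be the set of integers divisible by $p^2$ for some $p>z$. For $N\le n^n$ put $\omega(N)=z/N$ if $N\in\mathcal B$, and $\omega(N)=1/N$ otherwise. Since $z\sum_{p>z}p^{-2}=O(1)$, we have $\sum\omega=O(n\log n)$. So \eqref{eq:gibbs} gives
\[
\HH(N_K)\le\E\log N_K-\PP(N_K\in\mathcal B)\log z+O(\log n).
\]
By Theorem \ref{thm:ent}, $\PP(N_K\in\mathcal B)\le(\log n)^Cn^{-1/5}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sf} and Corollary \ref{cor:cyc}]
Apply Wood's theorem to the primes up to $y$ and Theorem \ref{thm:tail} to the others. Then let $y\to\infty$. For square-freeness the local factor is \eqref{eq:local}. For cyclicity it is $\sum_{a\ge0}p^{-a}\prod_{i\ge1}(1-p^{1-2i})=\prod_{i\ge1}(1-p^{-2i-1})$, and a non-cyclic Sylow $p$-subgroup forces $p^2\mid\tau$.
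\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spec}]
Fix $\varepsilon>0$. By the matrix Chernoff inequality \cite{Tropp}, the second smallest Laplacian eigenvalue exceeds $(1-\varepsilon)qn$ except with exponentially small probability. Hence $\E\log N_K\ge n\log(qn)-o(n)$. A random variable of entropy $h$ takes at least $e^h$ values. Apply Theorem \ref{thm:ent} with $q$ arbitrarily close to $1$.
\end{proof}

\subsection{Proof of the deferred proposition}\label{sec:deferred}

Let $p\le\exp(n^{1/5})$ be an odd prime. Put $m=p^2$ and $\T=\frac1m\Z/\Z$. Fix a set $Y$ of $\lfloor\sqrt n\rfloor$ ordinary vertices, and let $W$ be the set of the remaining ordinary vertices.

\subsubsection{Almost harmonic functions are spread out}

Call a $\T$-valued function $\phi$ on the vertices \emph{spread} if no arc of length $\delta$ contains $\phi(y)$ for more than $\beta n$ vertices $y\in W$.

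\begin{lemma}\label{lem:spread}
There is $\delta=\delta(q)>0$ such that the following holds for $p\ge1/\delta$. With probability at least $1-e^{-cn}$, every non-constant $\T$-valued function on $\Gamma$ that is harmonic on $W$ is spread.
\end{lemma}

Functions on $\Gamma_k$ lift to $\Gamma$, so the same statement follows for $\Gamma_k$.

\begin{proof}
Fix $\phi$. Take a list of disjoint pairs of vertices, with union $S$. Let $a_i$ be the difference of the values of $\phi$ on the $i$th pair. Put
\[
F(\theta)=\exp\Bigl(-4\beta\sum_i\|\theta a_i\|^2\Bigr),\qquad\rho=\frac1m\sum_{\theta\bmod m}F(\theta),\qquad n'=|W\setminus S|.
\]
Condition on all edges except those between $S$ and $W\setminus S$. Harmonicity at the different vertices of $W\setminus S$ then gives independent events. We have $|1-q+q\ee(t)|\le e^{-8\beta\|t\|^2}$ and $\|t\|^2+\|t'\|^2\ge\frac12\|t-t'\|^2$. By Fourier inversion each event has probability at most $\rho$. Hence
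\begin{equation}\label{eq:rows}
\PP(\phi\text{ is harmonic on }W)\le\rho^{n'}.
\end{equation}

Build the list greedily, adding a pair whenever this multiplies $\rho$ by at most $1-2\beta/120^2$. Since $\rho\ge1/m$, we stop with $|S|\le C\log m$. Let $\nu$ be the probability measure on $\Z/m$ proportional to $F$. Define a subadditive function on $\T$ by $|a|=(\E_{\theta\sim\nu}\|\theta a\|^2)^{1/2}$. As no further pair can be added, any two values of $\phi$ outside $S$ differ by an element of
\[
B=\{a\in\T:|a|\le1/120\}.
\]
If $a$ lies in the twelve-fold sumset $12B$, then $|a|\le1/10$, and so $|\hat\nu(a)|\ge1-2\pi^2/100\ge0.8$. By Parseval, $\sum_a|\hat\nu(a)|^2\le m\max\nu=1/\rho$. Therefore $|12B|\le2/\rho$.

The \emph{type} of $\phi$ consists of the list, the values of $\phi$ outside $W\setminus S$, and its value at the first vertex of $W\setminus S$. There are $e^{o(n)}$ types. Fix one, and let $U$ be the subgroup generated by $B$. We sum the probability of being harmonic on $W$ over the non-constant, non-spread functions of this type.
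\begin{itemize}
\item Suppose $12B\ne U$. Then there are elements of word length $0,3,6,9$ with respect to $B$. Their translates of $B$ are disjoint subsets of $12B$, so $|B|\rho\le1/2$. By \eqref{eq:rows} the sum is at most $2^{-n'}$.
\item Suppose $12B=U\ne0$. Then $\rho\le2/|U|$ and $|U|\ge p$. An arc of length $\delta$ contains at most $2\delta|U|$ points of a coset of $U$. So there are at most $m^22^n(2\delta)^{\beta n/2}|U|^{n'}$ functions to count. The sum is at most $m^24^n(2\delta)^{\beta n/2}$, which is below $2^{-n}$ for small $\delta$.
\item Suppose $U=0$. Then $\phi$ is determined by its type. It is constant outside $S$ and takes a different value somewhere in $S$. Each vertex of $W\setminus S$ is harmonic with conditional probability at most $\max(q,1-q)$, so the sum is at most $e^{-cn}$.\qedhere
\end{itemize}
\end{proof}

\subsubsection{One step forwards and one step backwards}

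Let $r_k$ be the $p$-rank of $G_k$, and let $k\in\{K-2,K-1\}$. We write $\epsilon$ for any quantity bounded by $e^{-c\sqrt n}$. Call $\Gamma_k$ \emph{good} if it is connected, it satisfies the conclusion of Lemma \ref{lem:spread}, and at least $\frac32\beta n$ vertices of $W$ and $\beta\sqrt n$ vertices of $Y$ are free for $k+1$. This has probability $1-\epsilon$.

\begin{lemma}\label{lem:forward}
Condition on $\Sigma$ and on a good $\Gamma_k$.
\begin{itemize}
\item[(A)] If $r_k=0$, then $\PP(p^i\mid N_{k+1})\le p^{-i}+\epsilon$ for $i=1,2$.
\item[(B)] In all cases, $\PP(r_{k+1}=r_k+1)\le p^{-1}+\epsilon$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $w$ be the vertex about to be split. By Observation \ref{obs:coins}, $x_{k+1}$ is a fixed divisor plus $\sum\xi_y(w-y)$, where $y$ runs over the free vertices and the $\xi_y\in\{0,1\}$ are fair coins. Also $\deg(u_{k+1})$ is a constant plus $\sum\xi_y$. If $\phi$ is spread, then $\|\phi(w)-\phi(y)\|\ge\delta/2$ for at least $\beta n/2$ free $y\in W$. So
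\begin{equation}\label{eq:cos}
\prod_{y\in W\text{ free}}\bigl|\cos\pi(\phi(w)-\phi(y))\bigr|\le e^{-cn}.
\end{equation}

(A) Here $M_k$ is invertible modulo $m$, and $Q$ is a quadratic polynomial in the coins modulo $m$. Let $\theta\not\equiv0\pmod m$, and let $\xi'_y$ be an independent copy of the coins in $Y$. By Cauchy--Schwarz, $|\E\,\ee(\theta Q/m)|^2$ is at most the expectation of the product in \eqref{eq:cos}, taken for a function $\phi$ with
\[
\mathcal L\phi=\frac{2\theta}m\sum_{y\in Y\text{ free}}(\xi_y-\xi_y')(w-y).
\]
This $\phi$ is harmonic on $W$. It is non-constant unless $\xi=\xi'$ on $Y$, which has probability $\epsilon$. So every non-trivial Fourier coefficient of $Q\bmod m$ is at most $\epsilon$, and (A) follows.

(B) By (A) we may assume $r_k\ge1$. By \eqref{eq:step}, the $p$-rank can increase only if $g\in pG_k$. In that case a fixed character $\phi$ of order $p$ vanishes on $g$. All non-zero multiples of $\phi$ are spread, so \eqref{eq:cos} bounds the probability of this by $p^{-1}+\epsilon$.
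\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:medium}]
Let $\mathcal A$ be an event that depends only on the isomorphism class of $G_{k+1}$ and implies $r_{k+1}\ge1$. The unmerged vertices of $\Gamma_{k+1}$ are exchangeable, so we may regard $\{u_{k+1},v_{k+1}\}$ as a uniformly random pair of them. A spread character of order $p$ separates at least half of all such pairs. By Observation \ref{obs:merge}, merging a separated pair lowers the $p$-rank by one. Hence
\[
\PP(\mathcal A)\le2\,\PP(\mathcal A,\ r_{k+1}=r_k+1)+\epsilon.
\]
Taking $k=K-2$ and using Lemma \ref{lem:forward}(B), we get $\PP(r_{K-1}\ge1)\le2/p+\epsilon$. Now take $k=K-1$, and separate the cases $r_{K-1}=0$ and $r_{K-1}\ge1$:
\[
\PP(p^2\mid N_K)\le2\Bigl(\frac1{p^2}+\frac2p\cdot\frac1p\Bigr)+\epsilon.\qedhere
\]
\end{proof}

\section{Proof of the entropy bound}\label{sec:entropy}

It remains to prove Theorem \ref{thm:ent}. Nothing from \S\ref{sec:deferred} is needed here.

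\subsection{Overview}

We measure how far a group with a list of marks is from the law it would have in Lvov's chain. We call this its \emph{deficiency}. Splitting a vertex turns the mark $x_{k+1}$ into the mark $e_{k+1}$. By reversibility, this hardly changes the deficiency.

On the other hand, a mark $x_j$ is a sum of earlier marks $e_l$ and of fresh coin tosses. We deduce that it is slightly less deficient than an earlier mark. So the deficiency decays if we keep adding new marks and forgetting old ones. A separate estimate controls the group itself, which cannot be forgotten.

We write $A\preceq B$ if $A\le B+(\log n)^{O(1)}$, uniformly in the indices involved. We write $A\approx B$ if $A\preceq B\preceq A$. All entropies and logarithms below are at most $n^4$. Events of probability $O(n^{-9})$, such as $\Gamma$ being disconnected, can therefore be ignored at a cost of $O(1)$.

\subsection{Definition of the deficiency}

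Fix a representative of every isomorphism class of finite abelian groups with a perfect symmetric pairing. Identify $G_k$ with its representative by a uniformly random isomorphism $\iota_k$, which depends on $\Gamma$ only through $\Gamma_k$. Inside an entropy, $G_k$ now stands for this representative, and a divisor stands for the image of its class under $\iota_k$.

\begin{definition}
For a list $Y$ of $i$ divisors and a further list $Z$, put
\begin{align*}
\KK_k(Y\mid Z)&=i\,\E\log N_k-\HH(Y\mid Z,G_k,\Sigma),\\
D_k&=\E\log(N_k|\Aut G_k|)-\HH(G_k\mid\Sigma).
\end{align*}
For $0\le a\le k\le b\le K$, put
\[
D_k[a,b]=D_k+\KK_k(e_{a+1},\dots,e_k,x_{k+1},\dots,x_b).
\]
\end{definition}

The quantity $\KK_k(Y\mid Z)$ is non-negative and obeys the chain rule. It does not decrease when $Z$ is replaced by a list that determines $Z$. It is unchanged when we apply an invertible integer matrix to $Y$, or add integer combinations of $Z$ to $Y$. The same rules hold after conditioning on an event $\Sigma=\sigma$.

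Since \eqref{eq:mu} is a probability measure, the sum of $1/(|G||\Aut G|)$ over $|G|\le(2n)^n$ is $n^{O(1)}$. So \eqref{eq:gibbs} gives $D_k\succeq0$.

\subsection{Reversibility conserves the deficiency}

\begin{proposition}\label{prop:rev}
If $a\le k<b$, then $D_k[a,b]=D_{k+1}[a,b]+O(K\log n)$.
\end{proposition}

\begin{proof}
Let $\mathcal C_k$ be the isomorphism class of $G_k$ with its pairing and its $b-a$ ordered marks. Given $\mathcal C_k$ and $\Sigma$, the list of marks is uniform on an orbit of $\Aut G_k$. By the orbit--stabilizer theorem,
\begin{equation}\label{eq:orbit}
D_k[a,b]=(b-a+1)\,\E\log N_k+\E\log|\Aut\mathcal C_k|-\HH(\mathcal C_k\mid\Sigma).
\end{equation}
For one mark, this is the relative entropy with respect to the edge weights of \cite{Lvov}. The first term changes by $O(K\log n)$, since $1/n\le Q\le n$.

Each mark other than $g$ gives an element $(h_i,t_i)\in H$, by the map in the proof of Lemma \ref{lem:step}. Its images in $G_k$ and $G_{k+1}$ are that mark at times $k$ and $k+1$, and $|t_i|\le n^{O(1)}$.

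By Lemma \ref{lem:step}(A), the class $\mathcal C_k$ and the numbers $Q,t_i$ determine $\mathcal C_{k+1}$. These numbers are determined modulo $1$ by $\mathcal C_k$, so there are only $n^{O(K)}$ possibilities for them. By Lemma \ref{lem:step}(B), the same holds in the other direction with the numbers $1/Q$ and $t_i/Q$. So the last term of \eqref{eq:orbit} changes by $O(K\log n)$.

Finally, consider the automorphisms of $H$ that preserve the coordinate $t$ and the pairing, and that fix $(0,1)$, $(g,Q)$ and all $(h_i,t_i)$. It does not matter which of the two pairings is meant, since they differ by $tt'/Q$. By Lemma \ref{lem:step}(A) this group is $\Aut\mathcal C_k$, and by (B) it is $\Aut\mathcal C_{k+1}$. So the middle term does not change.
\end{proof}

Write $D[a,b]=D_b[a,b]$. The deficiencies of one more new mark and of one more old mark are
\[
R(a,b)=\KK_b(x_{b+1}\mid e_{a+1},\dots,e_b),\qquad\Lambda(a,b)=\KK_b(e_a\mid e_{a+1},\dots,e_b).
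\]
The chain rule and Proposition \ref{prop:rev} give
\begin{gather}
D[a,b+1]-D[a,b]\approx R(a,b),\qquad D[a-1,b]-D[a,b]=\Lambda(a,b),\label{eq:incr}\\
\Lambda(a,b)\approx\KK_k(e_a\mid e_{a+1},\dots,e_k,x_{k+1},\dots,x_b)\qquad(a\le k\le b).\label{eq:left}
\end{gather}

\subsection{A new mark is less deficient than an old one}

Let $C_0=C_0(q)$ be large, and put
\begin{gather*}
\ell=\lceil2\log_2n\rceil,\qquad J=\lceil C_0\log n\rceil,\qquad L=\ell J,\\
s_0=\lceil C_0L^2\log n\rceil,\qquad s=Ls_0.
\end{gather*}
Thus $L=O(\log^2n)$ and $s=O(\log^7n)$. For $1\le i\le L$ define
\[
\lambda_i=(-1)^{i-1}2^{\lfloor(i-1)/J\rfloor}.
\]
For $2\le j\le L$, let $I_j=\{j-3,j-1,j\}$ if $j\equiv1\pmod J$, and $I_j=\{j-1,j\}$ otherwise. Then
\begin{equation}\label{eq:lambda}
\lambda_1=1,\qquad\max I_j=j,\qquad\sum_{i\in I_j}\lambda_i=0.
\end{equation}

\subsubsection{One combination of new marks has full entropy}

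\begin{lemma}\label{lem:fresh}
Let $b+L\le K$ and $X=\sum_{i\le L}\lambda_ix_{b+i}$. Then $\KK_b(X\mid e_1,\dots,e_b)\preceq0$.
\end{lemma}

\begin{proof}
It suffices to show that $\HH(X\mid\Gamma_b,\iota_b,\Sigma)\succeq\E\log N_b$. Write $X=\sum_{y\ne o}X_y(y-o)$. The coefficients at the special vertices take $n^{O(K)}$ values in all, so we may discard those terms.

With probability $1-O(n^{-9})$, for every ordinary $y$ and every $0\le j<\ell$ there is an $i$ with $|\lambda_i|=2^j$ such that $y$ is free for $b+i$. Select one such coin for each $y$ and $j$, and condition on all other coins. The ordinary coefficients $X_y$ are now independent, and each is uniform on an interval of $2^\ell\ge n^2$ integers.

Rounding modulo the columns of the reduced Laplacian shows that every element of $G_b$ has the form $\sum z_y(y-o)$ with $|z_y|\le2n$. So such vectors $z$ supported on ordinary vertices represent at least $N_b(4n+1)^{-2K}$ classes.

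Let $F$ be the set of values of $(X_y)$ lying in one class. The translates $F+z$, for $z$ in distinct classes, are disjoint and lie in a box of side $2^\ell+4n$. Hence each class has probability at most
\[
(1+4n2^{-\ell})^n(4n+1)^{2K}/N_b\le n^{O(K)}/N_b.\qedhere
\]
\end{proof}

\subsubsection{The comparison}

\begin{proposition}\label{prop:key}
Let $s\le a\le b$.
\begin{itemize}
\item[(A)] If $b+1\le K$, then $R(a,b)\preceq C\Lambda(a-s+1,b+1)$.
\item[(B)] If $b+s\le K$, then $R(a,b)\preceq\bigl(1-\frac1{2L}\bigr)\Lambda(a-s+1,b+s)$.
\end{itemize}
\end{proposition}

\begin{proof}
We work in $G_b$. Take $t=1$ in case (A) and $t=s$ in case (B). Put $z_i=x_{b+i}$ for $i\le t$, and
\[
P=(e_{a+1},\dots,e_b),\qquad S=\{a-s+1,\dots,a\}.
\]
Let $\KK^\sigma$ denote $\KK_b$ computed given $\Sigma=\sigma$. For $l\in S$ put
\[
\kappa_l(\sigma)=\KK^\sigma(e_l\mid P,\ e_{S\setminus l},\ z_1,\dots,z_t).
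\]
Then $0\le\kappa_l\le n^2$. The pairs in $S$ are exchangeable, so $\Lambda^*=\E\kappa_l(\Sigma)$ does not depend on $l$. By \eqref{eq:left}, $\Lambda^*\approx\Lambda(a-s+1,b+t)$.

\emph{Switching.} Consider the edges between the pair $l\in S$ and the pair $j=b+i$. Call $(l,i)$ \emph{positive} if they are exactly $v_lu_j$ and $u_lv_j$. Call it \emph{negative} if they are exactly $u_lu_j$ and $v_lv_j$. Each case has probability $\beta^2$, independently for different $(l,i)$. Switching from positive to negative leaves $\Gamma_b$ unchanged and replaces $z_i$ by $z_i-e_l$. It changes no other mark.

For $I\subset\{1,\dots,t\}$, call $l$ \emph{$I$-positive} if $(l,i)$ is positive for all $i\in I$. Define \emph{$I$-negative} likewise. If $l$ is $I$-positive in $\sigma$, let $\sigma^{l,I}$ be the result of making these $|I|$ switches. Then
\begin{equation}\label{eq:switch}
\KK^\sigma\bigl(e_l\mid P,\ e_{S\setminus l},\ (z_i-1_{i\in I}\,e_l)_{i\le t}\bigr)=\kappa_l(\sigma^{l,I}).
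\end{equation}
Switching preserves probabilities, so
\begin{equation}\label{eq:average}
\E\bigl[1_{l\text{ is }I\text{-positive}}\,\kappa_l(\Sigma^{l,I})\bigr]=\E\bigl[1_{l\text{ is }I\text{-negative}}\,\kappa_l(\Sigma)\bigr].
\end{equation}

\emph{Proof of (A).} Let $I=\{1\}$. For every $I$-positive $l$, by \eqref{eq:switch},
\[
\KK^\sigma(z_1\mid P)\le\KK^\sigma(z_1\mid P,z_1-e_l)=\KK^\sigma(e_l\mid P,z_1-e_l)\le\kappa_l(\sigma^{l,I}).
\]
With probability $1-O(n^{-9})$ there are at least $\beta^2s/2$ such $l$. Average over them and take expectations. Since \eqref{eq:average} is at most $\Lambda^*$, we get $R(a,b)\preceq2\beta^{-2}\Lambda^*$.

\emph{Proof of (B).} Put $\gamma=1/(10L)$. We first sharpen the bound on \eqref{eq:average} for $|I|\le3$. Both $\kappa_l$ and the law of $\Sigma$ are invariant under permutations of the pairs $b+1,\dots,b+s$. So we may average the right side of \eqref{eq:average} over all sets $I$ of the given size. Let $Z$ be the number of $i\le s$ for which $(l,i)$ is negative. The average is at most $\E[(Z/s)^{|I|}\kappa_l]$. By Chernoff's inequality, this is at most
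\begin{equation}\label{eq:sharp}
(1+\gamma)^3\beta^{2|I|}\Lambda^*+O(n^{-7}).
\end{equation}

Fix disjoint sets $S_2,\dots,S_L\subset S$ of size $s_0$. With probability $1-O(n^{-9})$, every $S_j$ has at least $(1-\gamma)\beta^{2|I_j|}s_0$ elements that are $I_j$-positive. We restrict to such $\sigma$. Choose an $I_j$-positive $l_j\in S_j$ minimizing $\kappa_l(\sigma^{l,I_j})$, and call the minimum $\kappa^{(j)}(\sigma)$. A minimum is at most an average, so \eqref{eq:sharp} gives
\begin{equation}\label{eq:chosen}
\E\kappa^{(j)}\preceq\frac{(1+\gamma)^3}{1-\gamma}\Lambda^*\le\Bigl(1+\frac1{2L}\Bigr)\Lambda^*.
\end{equation}

For $i\le L$ put
\[
z_i'=z_i-\sum_{j:\,i\in I_j}e_{l_j}.
\]
By \eqref{eq:lambda}, the divisor $X=\sum\lambda_iz_i$ also equals $\sum\lambda_iz'_i$. Moreover $(z_i-z_i')_{2\le i\le L}$ is the image of $(e_{l_j})_{2\le j\le L}$ under a unitriangular matrix. Therefore
\begin{align*}
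\KK^\sigma(z_1,\dots,z_L\mid P)-\KK^\sigma(X\mid P)&=\KK^\sigma(z_2,\dots,z_L\mid P,X)\\
&\le\KK^\sigma(z_2,\dots,z_L\mid P,z')\\
&=\KK^\sigma(e_{l_2},\dots,e_{l_L}\mid P,z')\\
&\le\sum_{j=2}^L\KK^\sigma(e_{l_j}\mid P,e_{S\setminus l_j},z').
\end{align*}
Given $e_{S\setminus l_j}$, the list $z'$ is equivalent to $(z_i-1_{i\in I_j}e_{l_j})_{i\le L}$. By \eqref{eq:switch}, the $j$th term is thus at most $\kappa^{(j)}(\sigma)$.

Now take expectations. By the chain rule and the exchangeability of the $z_i$, we have $\KK_b(z_1,\dots,z_L\mid P)\ge L\,R(a,b)$. By Lemma \ref{lem:fresh}, $\KK_b(X\mid P)\preceq0$. So \eqref{eq:chosen} yields
\[
L\,R(a,b)\preceq(L-1)\Bigl(1+\frac1{2L}\Bigr)\Lambda^*\le\Bigl(L-\frac12\Bigr)\Lambda^*.\qedhere
\]
\end{proof}

\subsection{The deficiency of the group itself}

\subsubsection{The number of generators}

\begin{lemma}\label{lem:rank}
There is $r=O(\log n)$ such that, for each $k$, the group $G_k$ is generated by $r$ elements with probability $1-O(n^{-9})$.
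\end{lemma}

\begin{proof}
Let $j=\lceil C_0\log n\rceil$ and $r=4j$. Suppose that the $p$-rank exceeds $r$ for some prime $p$. Then there are $4j$ vertices of $\Gamma_k$ whose evaluations are independent on the harmonic functions modulo $p$. Among them, $2j$ are of the same kind (merged or unmerged). Arrange these in pairs $\{a_i,a_i'\}$ and merge each pair, obtaining $\Gamma'$. By Observation \ref{obs:merge}, the harmonic functions modulo $p$ on $\Gamma'$ form a space of dimension at least $3j$, and all of them are harmonic on $\Gamma_k$.

Fix the pairs, in at most $n^{2j}$ ways, and condition on $\Gamma'$. The prime $p$ divides $\tau(\Gamma')\ne0$, so there are at most $n^2$ choices for it. Using only $\Gamma'$ and $p$, choose vertices $y_1,\dots,y_j$ and harmonic functions $\phi_1,\dots,\phi_j$ on $\Gamma'$ that vanish on all the $a_i$ and satisfy $\phi_h(y_{h'})=1_{h=h'}$.

Harmonicity of $\phi_h$ at $a_i$ in $\Gamma_k$ determines the multiplicity of the edge $a_iy_h$ modulo $p$, once the edges from $a_i$ to vertices other than $y_1,\dots,y_j$ are known. Whenever $y_h$ has exactly one edge to $\{a_i,a_i'\}$, this multiplicity is a fair coin, and these coins are independent.

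Outside an event of probability $n^{3j}e^{-cj^2}$, every choice of $j$ pairs and $j$ further vertices gives at least $cj^2$ such coins. The total probability is at most $n^{3j}e^{-cj^2}+n^{2j+2}2^{-cj^2}=O(n^{-9})$.
\end{proof}

\subsubsection{A recursion}

Write $G_k\cong\bigoplus_i\Z/d_i$ with $d_{i+1}\mid d_i$. Put
\[
h_k=\E\log N_k-\HH(N_k\mid\Sigma),\qquad\nu_k=\E\log(N_k/d_1),\qquad B_k=h_k+2r\nu_k.
\]
Apply \eqref{eq:gibbs} with the weights $1/N$ and $\dv(N)^2/N$ on $N\le(2n)^n$. Both have total mass $n^{O(1)}$, so
\begin{equation}\label{eq:divisor}
h_k\succeq0,\qquad\E\log\dv(N_k)\preceq h_k/2.
\end{equation}

\begin{proposition}\label{prop:group}
We have $D_k\preceq2B_k$. For $k<K$,
\[
B_{k+1}\preceq\Bigl(1-\frac1{2r}\Bigr)B_k+5r(\log n)\,R(k,k).
\]
\end{proposition}

\begin{proof}
Write $G=G_k$, $N=N_k$ and $R=R(k,k)$.

\emph{Automorphisms.} An element $\alpha\in\Aut G$ acts on the cyclic group $d_2G$ by a scalar $\lambda$ modulo $d_1/d_2$. Since $\alpha$ preserves the pairing, $\lambda^2\equiv1$, which leaves at most $2\dv(N)$ choices. The map $\alpha-\lambda$ sends $G$ into its $d_2$-torsion, which has order at most $(N/d_1)^2$. So $|\Aut G|\le2\dv(N)(N/d_1)^{2r}$ when $G$ has $r$ generators. Together with \eqref{eq:divisor} and Lemma \ref{lem:rank}, this gives $D_k\preceq\frac32h_k+2r\nu_k\preceq2B_k$.

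\emph{Two tools.} Let $g$ be the class of $x_{k+1}$. Let $\E'$ and $\PP'$ refer to a uniform element $g'$ of the given group $G$. For positive functions $f$ on $G$, inequality \eqref{eq:gibbs} gives
\begin{equation}\label{eq:transfer}
\E\log f(g)\le R+\E\log\E'f(g').
\end{equation}
Squaring a Gauss sum gives, for $\theta\in\Z$,
\begin{equation}\label{eq:gauss}
|\E'\ee(\theta\langle g',g'\rangle)|^2\le\PP'(2\theta g'=0)\le2\gcd(\theta,d_1)/d_1.
\end{equation}

\emph{The entropy of the order.} Let $f(g)=d_1\PP'(\langle g',g'\rangle=\langle g,g\rangle)$. Parseval and \eqref{eq:gauss} give $\E'f\le2\dv(N)$. By \eqref{eq:step}, $G$ and $N_{k+1}$ determine $\langle g,g\rangle$, and this leaves $Nf(g)/d_1$ possibilities for $g$. Hence
\[
\HH(N_{k+1}\mid\Sigma)\succeq\HH(g\mid G,\Sigma)-\E\log\frac{Nf(g)}{d_1}=\E\log d_1-R-\E\log f(g).
\]
By \eqref{eq:transfer} and \eqref{eq:divisor},
\begin{equation}\label{eq:h}
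h_{k+1}\preceq h_k/2+\nu_k+2R.
\end{equation}

\emph{The non-cyclic part.} Define the integer $\chi(g)$ by requiring that $\langle g,g\rangle$ have order $d_1/\chi(g)$. In lowest terms, $Q=A/(d_1/\chi)$ for some positive integer $A$. By \eqref{eq:step}, the exponent $d_1'$ of $G_{k+1}$ is divisible by $A$. It is also divisible by the exponent of $G/\Z g$, and hence by $d_2$. As $\gcd(A,d_2)$ divides $\chi$, we get $d_1'\ge Ad_2/\chi$. Thus
\begin{equation}\label{eq:nc}
\frac{N_{k+1}}{d_1'}\le\frac{\chi^2}{d_2}\cdot\frac N{d_1}\le\chi^2\Bigl(\frac N{d_1}\Bigr)^{1-1/r},
\end{equation}
when $G$ has $r$ generators.

For uniform $g'$, the $p$-parts of $\chi(g')$ are independent. For $p^j\mid d_1$, the condition $p^j\mid\chi(g')$ says that $(d_1/p^j)\langle g',g'\rangle=0$. By \eqref{eq:gauss} and Fourier inversion, it has probability at most $5p^{-j/2}$. When $j=1$ it has probability at most $2/p$, because for odd $p$ it is the vanishing of a non-zero quadratic form on $G/pG$.

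Put $\varepsilon=1/\log n$. Since $N$ has at most $n^2$ prime factors,
\[
\log\E'\chi(g')^\varepsilon\le C\sum_{p\mid N}p^{2\varepsilon-1}\le C\sum_{i\le n^2}i^{2\varepsilon-1}=O(\log n).
\]
So \eqref{eq:transfer} gives $\E\log\chi(g)\preceq R\log n$. By \eqref{eq:nc},
\begin{equation}\label{eq:nu}
\nu_{k+1}\preceq(1-1/r)\nu_k+2R\log n.
\end{equation}
Adding $2r$ times \eqref{eq:nu} to \eqref{eq:h} completes the proof.
\end{proof}

\subsection{A choice of weights for which the deficiency decays}

We now forget old marks at the rate $\eta=(\log n)^{-10}$. Note that
\begin{equation}\label{eq:eta}
\eta sL=o(1),\qquad\eta Lr^2\log n=o(1),\qquad\eta K/L\ge c\log^2n.
\end{equation}
For $K/2\le b\le K$, put
\[
\Phi_b=\sum_{i\ge0}\eta(1-\eta)^iD[b-i,b].
\]
Let $\bar R_b$ (for $b<K$) and $\bar\Lambda_b$ be the same averages of $R(b-i,b)$ and $\Lambda(b-i,b)$. Here a negative first index is replaced by $0$, and $\Lambda(0,b)=0$. The terms with $b-i<s$ have total weight below $n^{-9}$, so they may be ignored when we apply Proposition \ref{prop:key}.

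We have $\Phi_b\ge D_b\succeq0$ and $R(b,b)\le\bar R_b$. From \eqref{eq:incr} we get
\begin{align}
\Phi_{b+1}&\approx\eta D_{b+1}+(1-\eta)(\Phi_b+\bar R_b),\label{eq:phi}\\
(1-\eta)\bar\Lambda_b&=\eta(\Phi_b-D_b)\preceq\eta\Phi_b.\label{eq:lbar}
\end{align}

\paragraph{Slow growth at all times.}
Proposition \ref{prop:key}(A) and \eqref{eq:lbar} give the first inequality below. Inserting it in \eqref{eq:phi}, together with $D_{b+1}\le\Phi_{b+1}$, gives the second:
\begin{equation}\label{eq:slow}
\bar R_b\preceq C\eta\Phi_{b+1},\qquad\Phi_{b+1}\preceq(1+C\eta)\Phi_b\qquad(K/2\le b<K).
\end{equation}

\paragraph{Decay up to time $K-s$.}
Let $K/2\le b\le K-s$. Proposition \ref{prop:key}(B) and \eqref{eq:lbar}, followed by \eqref{eq:slow} and \eqref{eq:eta}, give
\[
\bar R_b\preceq\Bigl(1-\frac1{2L}\Bigr)(1-\eta)^{-2s}\eta\Phi_{b+s}\preceq\Bigl(1-\frac1{3L}\Bigr)\eta\Phi_b.
\]
By \eqref{eq:phi} and Proposition \ref{prop:group},
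\begin{align*}
\Phi_{b+1}&\preceq\Bigl(1-\frac\eta{3L}\Bigr)\Phi_b+2\eta B_{b+1},\\
B_{b+1}&\preceq\Bigl(1-\frac1{2r}\Bigr)B_b+5r\eta(\log n)\Phi_b.
\end{align*}
Put $\Psi_b=\Phi_b+8r\eta B_b$. Using \eqref{eq:eta} again, we find
\[
\Psi_{b+1}\preceq\Bigl(1-\frac\eta{3L}+50r^2\eta^2\log n\Bigr)\Phi_b+(8r-2)\eta B_b\preceq\Bigl(1-\frac\eta{4L}\Bigr)\Psi_b.
\]
We start from $\Psi_{K/2}\le n^5$ and iterate $K/2-s$ times. By \eqref{eq:eta}, the initial value is multiplied by at most $e^{-c\log^2n}$. The additive errors sum to $(\log n)^{O(1)}$. Hence $\Psi_{K-s}\preceq0$, and so $\Phi_{K-s}\preceq0$ and $B_{K-s}\preceq0$.

\paragraph{The last $s$ steps.}
Since $\eta s=o(1)$, \eqref{eq:slow} shows that $\Phi_{b+1}\preceq0$ and $R(b,b)\preceq0$ for $K-s\le b<K$. Proposition \ref{prop:group} then gives $B_K\preceq0$. Therefore
\[
\E\log N_K-\HH(N_K)\le h_K\le B_K\le(\log n)^{O(1)}.
\]
This proves Theorem \ref{thm:ent}, and with it Theorems \ref{thm:sf} and \ref{thm:tail}. \qed

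\end{document}
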